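# Dormant opers and generalized theta functions

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a smooth projective curve of genus $g$, and let $\Theta$ be the determinant line bundle on the moduli of rank $r$ bundles on $X$ with fixed determinant. The sections of $\Theta^k$ are the generalized theta functions of level $k$. When $X$ acquires a node, their space breaks into pieces attached to the normalization. Narasimhan and Ramadas [NR] proved such a factorization by algebro-geometric methods in rank two, and Sun [Su] proved it in every rank. It leads to a proof of the Verlinde formula [SZ]. The pieces, however, belong to the singular curve, and for a smooth curve one learns only a dimension.

We show that when $k+r$ is the characteristic of the ground field, the space of generalized theta functions has a canonical spectral decomposition on every curve, and we determine that decomposition.

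The operators come from the work of Beilinson and Drinfeld [BD], who quantized the Hitchin system by commuting differential operators on $\Theta^{-r}$. This line bundle has no global sections. In characteristic $p$ the operators commute with $p$-th powers, so they also act on $\Theta^{p-r}$. Their joint eigenvalues are opers, that is, certain differential operators of order $r$ on $X$. The problem is to decide which opers occur, and with what multiplicities.

An oper is called *dormant* if its $p$-curvature is zero. Dormant opers were studied by Mochizuki [Mc] in rank two and by Joshi and Pauly [JP] in higher rank. Joshi [Jo] conjectured a formula for their number, and Wakabayashi [W1] proved it for $p>r\cdot\max(g-1,2)$. The answer is $r^{-g}$ times the Verlinde number of level $p-r$. We will see that this equality of numbers comes from an isomorphism of modules.

The statements require the following data.

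(1) The ground field $\Bbbk$ is algebraically closed of characteristic $p>r\ge2$. The curve $X$ is irreducible and projective, of arithmetic genus $g\ge0$, with at most nodes. We fix a finite set $I$ of smooth points, and another smooth point $o$ with a local parameter.

(2) The level $k>0$ is such that $p$ divides $k+r$. Each $x\in I$ carries a partition $\lambda(x)$ with
$$k\ge\lambda_1(x)\ge\dots\ge\lambda_r(x)\ge0 .$$
Put $e_i(x)=\lambda_i(x)+r-i$ and $|\lambda|=\sum_x|\lambda(x)|$. We fix a line bundle $\Lambda$ whose degree $d$ satisfies
$$kd\equiv|\lambda|\pmod r.\tag{$*$}$$

(3) Let $\mathcal M$ be the stack of rank $r$ vector bundles $E$ on $X$ with an isomorphism $\det E\cong\Lambda$. Let $\Theta=\det R\Gamma(X,E)^{-1}$. With $\mathbb S$ denoting Schur functors, the space of parabolic theta functions is
$$V_\lambda=H^0(\mathcal M,\Theta^k\otimes\mathbb S_\lambda),\qquad \mathbb S_\lambda=\bigotimes_{x\in I}\mathbb S_{\lambda(x)}(E_x).$$

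(4) Let $\mathcal P_\lambda$ be the scheme of dormant $PGL_r$-opers with a regular singularity at each $x\in I$, with exponents $e_i(x)-|\lambda(x)|/r\in\mathbb F_p$. See Definition 1.1, and §6 for nodal curves. This scheme is finite, and we do not assume that it is reduced.

(5) Let $\mathfrak z$ be the polynomial ring in the Taylor coefficients of an oper at $o$. It maps onto $\mathcal O(\mathcal P_\lambda)$, and it acts on $V_\lambda$ by the quantum Hitchin Hamiltonians (§1).

**Spectral theorem.** *Let $k=p-r$. Then $\mathfrak z$ acts on $V_\lambda$ through $\mathcal O(\mathcal P_\lambda)$, and $V_\lambda$ is a free $\mathcal O(\mathcal P_\lambda)$-module of rank $r^g$. In particular, the algebra generated by the Hamiltonians in $\operatorname{End}(V_\lambda)$ is the coordinate ring of the scheme of dormant opers.*

**Vanishing theorem.** *Let $X$ be smooth and $k=mp-r$. The Hamiltonians on $V_\lambda$ are the coefficients of an oper whose $p$-curvature $\psi$ satisfies $\psi^m=0$.*

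The first result is Theorem 5.1 for smooth curves and Theorem 6.1 for nodal curves. The second is Theorem 2.1. For $m>1$ we do not determine the module structure.

Thus the quantum Hitchin equations with eigenvalue $\sigma$ have a nonzero solution of level $p-r$ exactly when $\sigma$ is dormant. In that case the solutions form a space of dimension $r^g$. For example, let $g=r=2$ and $I=\emptyset$. The theta functions are then the forms of degree $p-2$ on $\mathbb P^3$. For a general curve they split into $(p^3-p)/24$ eigenspaces of dimension four.

The closest earlier result is that of Mukhin, Tarasov and Varchenko [MTV], for $X=\mathbb P^1$ over $\mathbb C$. It identifies the Bethe algebra of the Gaudin model with the ring of an intersection of Schubert varieties. Rybnikov [Ry] treats all semisimple Lie algebras. The Gaudin model modulo $p$, again on $\mathbb P^1$, was considered by Varchenko [Va] and by Wakabayashi [W2]. The spectral theorem is an analogue of [MTV] in every genus. It can also be read as a characteristic $p$ counterpart of the analytic Langlands correspondence proposed in [EFK], with zero $p$-curvature in place of real monodromy. A parallel between that correspondence and characteristic $p$ is pointed out in [BT].

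The proof has three steps.

The first step is the vanishing theorem. We write the coefficients of the inverse of the oper as contractions of certain polynomials in a vector $v$ and a covector $w$. On an integrable module of level $k$, the $j$-th polynomial is divisible by $\langle w,v\rangle^{j-k}$. For $j>k$, contracting it therefore produces a factor $k+r$, which is zero in $\Bbbk$.

The second step is the equality $\dim V_\lambda=r^g\operatorname{length}\mathcal P_\lambda$. As in [JP], dormant opers correspond to subbundles of the Frobenius direct image of a line bundle. We evaluate theta functions on the resulting finite Quot scheme, following the method of Belkale [Be] and Marian and Oprea [MO]. A codimension estimate shows that the evaluation is bijective, so the Verlinde formula is not needed as an input.

The third step is a degeneration. We add many marked points and let them collide in groups of $r$. The corresponding dormant opers form an irreducible family which contains $\mathcal P_\lambda$ and is smooth along it. The theta functions give a Cohen–Macaulay module on this family near $\mathcal P_\lambda$, and such a module is free. The use of colliding points is modelled on [MTV], and a similar use of the Cohen–Macaulay property occurs in [BT].

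The Hamiltonians are defined in §1 and the vanishing theorem is proved in §2. The family of dormant opers is studied in §3, and the dimension is computed in §4. The degeneration is carried out in §5. In §6 we treat nodal curves and relate the spectrum to factorization. Until then $X$ is smooth.

## §1 Opers and the quantum Hitchin system

Differential operators are understood in the crystalline sense. Thus $\partial^p$ is a nonzero central element of the local ring of operators $\mathcal D$. Operators commute with $p$-th powers, so they are unaffected by twisting with a Frobenius pull-back. Fix a square root of $\omega_X$ and put $N_0=\omega_X^{(1-r)/2}$.

**Definition 1.1.** An *oper* over a $\Bbbk$-algebra $R$, on an open subset of $X$, is an $R$-linear differential operator $D:N_0\to N_0\otimes\omega_X^r$ which in a local coordinate $t$ has the form
$$D=\partial^r+u_2\partial^{r-2}+\dots+u_r .$$
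Its *$p$-curvature* $\psi$ is multiplication by $\partial^p$ on $\mathcal D/\mathcal DD$. It is *dormant* if $\psi=0$.

The oper has a *regular singularity* at $t=0$ if $t^rD\in R[[t]][t\partial]$. The reduction of $t^rD$ modulo $t$ is then a monic polynomial $\chi(t\partial)$, the *indicial polynomial*. Its roots are the *exponents*.

Let $\mathrm{Op}_\lambda$ be the scheme of opers on $X\smallsetminus I$ which have at each $x\in I$ a regular singularity with indicial polynomial
$$\chi_{\lambda(x)}(a)=\prod_{i=1}^r\Bigl(a-e_i(x)+\frac{|\lambda(x)|}{r}\Bigr).$$
It is an affine subspace, possibly empty, of a finite-dimensional space of operators. The closed subscheme defined by $\psi=0$ is $\mathcal P_\lambda$.

Put $\mathfrak z=\Bbbk[u_{i,j}:2\le i\le r,\ j\ge0]$. An operator is determined by its Taylor expansion $u_i=\sum_j u_{i,j}t^j$ at $o$, so $\mathfrak z\to\mathcal O(\mathrm{Op}_\lambda)$ is surjective.

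Let $\mathbb W$ be the ring of Witt vectors of $\Bbbk$. Lift $X$, its points, the local parameters and the line bundles to $\mathbb W$. Let $G=SL_r$ and $\mathfrak g=\mathfrak{sl}_r$.

For a nonempty finite set $J$ of points, let $\mathcal M_J\to\mathcal M$ be the scheme of bundles trivialized on the formal discs at $J$. It is flat over $\mathbb W$. At each point of $J$ the loop group acts on $\mathcal M_J$ by regluing, and the affine Lie algebra $\hat{\mathfrak g}$ acts with level $j$ on local sections of $\Theta^j$.

Let $E^0_{ab}=E_{ab}-\delta_{ab}\,\mathrm{Id}/r\in\mathfrak g$, and define matrices of currents by
$$\mathsf E(z)_{ab}=\sum_{j\in\mathbb Z}(E^0_{ab}t^{-j-1})z^j,\qquad \mathsf E_+(z)_{ab}=\sum_{j\ge0}(E^0_{ab}t^{-j-1})z^j .$$
Let $U=U(t^{-1}\mathfrak g[t^{-1}])$, taken over $\mathbb W$. Talalaev's column determinant [Ta] is
$$\mathsf D=\operatorname{cdet}(\partial_z+\mathsf E_+(z))=\partial_z^r+\sum_{i=2}^r\sum_{j\ge0}S_{i,j}\,z^j\partial_z^{r-i},\qquad S_{i,j}\in U .$$
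We write $\hat{\mathsf D}$ for the normally ordered column determinant of $\partial_z+\mathsf E(z)$. It is also defined over $\mathbb W$, and it agrees with $\mathsf D$ on vectors killed by $\mathfrak g[[t]]$.

We use two known theorems.

**Theorem 1.1.** *The following hold in characteristic zero at level $-r$.*

1. *The $S_{i,j}$ commute in $U$, and they are $G[[t]]$-invariant vectors of the vacuum module.*
2. *Let $f$ be a local section of $\Theta^{-r}$ on $\mathcal M_J$. The series $\hat{\mathsf D}f$ formed at the points of $J$ are the Laurent expansions of one operator $N_0\to N_0\otimes\omega_X^r$ on $X\smallsetminus J$. Its coefficients are local sections of $\Theta^{-r}$, its leading coefficient is $f$, and its next coefficient is zero.*
3. *Let $f$ lie in the top component of the module induced from $\mathbb S_\nu(\text{standard})^*$. Then $z^r\hat{\mathsf D}f$, written as a polynomial in $z\partial_z$, has no pole at $z=0$, and its value there is $\chi_\nu(z\partial_z)f$.*

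Part (1) is [CM, Theorem 3.1]. The same paper identifies $\mathsf D$, through the Miura transformation, with the universal oper of Feigin and Frenkel [FF]. Part (2) is the local-to-global principle of [BD, §3]; see also [FB, Chapters 10 and 18]. In part (3) only the zero modes contribute at $z=0$, and they give the Capelli determinant.

**Theorem 1.2** ([Ma], [Fa]). *Let $\mathrm{Gr}$ be the affine Grassmannian of $G$. Every section of $\Theta^k$ on $\mathrm{Gr}_\Bbbk$ lifts to $\mathrm{Gr}_{\mathbb W}$. In characteristic zero, $H^0(\mathrm{Gr},\Theta^k)$ is dual to the integrable vacuum module $L_k$ of level $k$.*

Regluing a fixed bundle at $o$ gives a surjection $\mathrm{Gr}\to\mathcal M$. Some projective subscheme of $\mathrm{Gr}$ therefore dominates the integral stack $\mathcal M$. It follows that every vector bundle on $\mathcal M$ has a finite-dimensional space of sections, and that $H^0(\mathcal M,\mathcal O)=\Bbbk$.

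A section $s\in V_\lambda$ is a $G[[t]]$-invariant section on $\mathcal M_{\{o\}}$. Theorem 1.1(1) holds over $\mathbb W$ by flatness, and hence modulo $p$. Since $k=-r$ in $\Bbbk$, the section $S_{i,j}s$ is again invariant. The rule $u_{i,j}\mapsto S_{i,j}$ thus defines an action of $\mathfrak z$ on $V_\lambda$. These operators are the *quantum Hitchin Hamiltonians*.

The same definition applies when $\mathbb S_\lambda$ is replaced by any bundle, or family of bundles, constructed functorially from $E|_{X\smallsetminus o}$. The action commutes with functorial maps between such bundles.

**Proposition 1.1.** *The ring $\mathfrak z$ acts on $V_\lambda$ through $\mathcal O(\mathrm{Op}_\lambda)$. This holds without the restriction $\lambda_1(x)\le k$.*

*Proof.* Take $J=I\cup\{o\}$, and let $f$ be a section of $\Theta^{-r}$ on an affine open subset of $\mathcal M_J$ over $\mathbb W$. The operator in Theorem 1.1(2) has an integral expansion at $o$. Expansion at $o$ is injective modulo $p$, so the operator itself is integral. Sections on affine open sets lift from $\Bbbk$ to $\mathbb W$, so part (2) holds over $\Bbbk$.

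For $\xi\in\hat{\mathfrak g}$ we have $\xi(fh^p)=(\xi f)h^p$. Hence part (2) also holds for local sections of $\Theta^k$. Part (3) reduces modulo $p$ as well, because the induced module is free over $\mathbb W$.

Now apply this to the components of $s\in V_\lambda$. They are sections of $\Theta^k$ on $\mathcal M_J$. They are invariant at $o$, and they transform by $\mathbb S_{\lambda(x)}(\Bbbk^r)^*$ at $x\in I$. So $\mathsf Ds$ extends to $X\smallsetminus I$, with regular singularities and indicial polynomials $\chi_{\lambda(x)}s$. As this holds for all $s$, the operator $\mathsf D$ is a point of $\mathrm{Op}_\lambda$ with values in the image of $\mathfrak z$ in $\operatorname{End}(V_\lambda)$. $\square$

## §2 The vanishing theorem for the $p$-curvature

The matrix $\mathsf M=\partial_z+\mathsf E_+(z)$ is a Manin matrix, that is, $[\mathsf M_{ab},\mathsf M_{a'b'}]=[\mathsf M_{a'b},\mathsf M_{ab'}]$ (see [CM]). In characteristic zero set
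$$h_j=\frac1{j!}\sum_{\sigma\in S_j}\ \sum_{a_1,\dots,a_j}\mathsf M_{a_1a_{\sigma(1)}}\cdots \mathsf M_{a_ja_{\sigma(j)}} .$$
The MacMahon theorem for Manin matrices ([GLZ], [Mo, §3.2]) says that
$$\operatorname{cdet}(u+\mathsf M)\cdot\sum_{j\ge0}(-1)^jh_ju^{-r-j}=1 .$$
Let $\eta_j$ be the result of applying the differential operator $h_j$ to the function $1$. Then
$$\mathsf D(\partial_z+u)\Bigl(\sum_{j\ge0}(-1)^j\eta_ju^{-r-j}\Bigr)=1,\tag{2.1}$$
where $\mathsf D(\partial_z+u)$ is $\mathsf D$ with $\partial_z$ replaced by $\partial_z+u$. This identity determines the $\eta_j$ recursively. It shows that their Taylor coefficients are polynomials in the $S_{i,j}$ with integer coefficients. In particular $\eta_j\in U[[z]]$.

Introduce commuting variables $v_1,\dots,v_r,w_1,\dots,w_r$. Put $c=\sum_a v_aw_a$, and let $\Pi$ be the matrix $(v_aw_b)$, so that $\Pi^2=c\Pi$. We have
$$\sum_{a,b}v_aw_b\mathsf M_{ab}=c\,\partial_z+y(z),\qquad y(z)=\frac{\Pi-c/r}{t-z},$$
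where $1/(t-z)$ is expanded in powers of $z$. Define
$$\beta_j=\frac1{j!}\,(c\,\partial_z+y(z))^j\cdot1 .$$
This is bihomogeneous of bidegree $(j,j)$ in $(v,w)$. The coefficients of $y(z)$ commute with one another, so
$$\sum_j\beta_ju^j=\exp\int_0^u y(z+c\tau)\,d\tau .\tag{2.2}$$

Let $\langle\ \rangle$ be the linear form given in multi-index notation by $\langle v^\alpha w^{\alpha'}\rangle=\delta_{\alpha\alpha'}\,\alpha!$. Directly from the definitions,
$$\eta_j=\langle\beta_j\rangle,\qquad \langle cF\rangle=(r+j)\langle F\rangle\quad\text{for $F$ of bidegree }(j,j).\tag{2.3}$$

**Lemma 2.1.** *In characteristic zero, and for $j\ge k$, the image of $\beta_j$ in $L_k[v,w][[z]]$ is divisible by $c^{j-k}$.*

*Proof.* Let $\Phi$ be the Fock space of $r$ pairs of charged fermions $\phi_a,\phi_a^*$, on which $E_{ab}(z)$ acts by ${:}\phi_a(z)\phi_b^*(z){:}$. The vacuum of $\Phi^{\otimes k}$ generates $L_k$ under $\hat{\mathfrak g}$.

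Suppose that $c=1$. Then $\phi_v=\sum v_a\phi_a$ and $\phi_w^*=\sum w_a\phi_a^*$ form one pair of charged fermions, whose current is $\Pi(z)$. The boson–fermion correspondence gives
$$\exp\Bigl(\int_0^u\frac{\Pi\,d\tau}{t-z-\tau}\Bigr)|0\rangle=c\,|0\rangle+u\,{:}\phi_v(z+u)\phi_w^*(z){:}\,|0\rangle .$$
The right side has bidegree $(1,1)$.

On the vacuum of $\Phi^{\otimes k}$, the series (2.2) gives the $k$-th tensor power of this vector, followed by the exponential of the scalar part of $y$. When $c=1$ the latter does not depend on $v$ or $w$. So on the hypersurface $c=1$, the vector $\beta_j|0\rangle$ agrees with a form of bidegree $(k,k)$. By homogeneity it equals $c^{j-k}$ times that form. $\square$

**Lemma 2.2.** *For $j>k$, the coefficients of $\eta_j$ act by zero on $V_\lambda$.*

*Proof.* Take $s\in V_\lambda$ and a $\Bbbk$-point of $\mathcal M_{\{o\}}$. The point defines a map $\mathrm{Gr}\to\mathcal M$, along which $\mathbb S_\lambda$ is trivial. Each component of $s$ pulls back to a section of $\Theta^k$, and we lift this section to $\mathbb W$ by Theorem 1.2.

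The big cell of $\mathrm{Gr}$ is the group $\ker(G[t^{-1}]\to G)$. On it $\Theta$ has an invariant trivialization, so the lifted section becomes a function $f$. Define $\varphi:U\to\mathbb W$ by $\varphi(a)=(af)(1)$. Modulo $p$, this computes the chosen component of $as$ at the chosen point. After inverting $p$, it factors through $L_k$.

In the loop group, the exponential (2.2) is
$$\gamma=\Bigl(1-\frac{u\Pi}{t-z}\Bigr)^{-1}\Bigl(1-\frac{uc}{t-z}\Bigr)^{1/r}.$$
Since $p\nmid r$, its entries lie in $\mathbb W[v,w,t^{-1}][[u,z]]$. Therefore
$$\sum_j\varphi(\beta_j)u^j=f(\gamma)\in\mathbb W[v,w][[u,z]] .$$
By Lemma 2.1 and Gauss's lemma, $\varphi(\beta_j)=c^{j-k}F_j$ with $F_j\in\mathbb W[v,w][[z]]$ of bidegree $(k,k)$. For $j>k$, formula (2.3) now gives
$$\varphi(\eta_j)=(r+k)(r+k+1)\cdots(r+j-1)\,\langle F_j\rangle\equiv0\pmod p .$$
Thus $\eta_js$ vanishes at every point of the reduced stack $\mathcal M$. $\square$

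**Theorem 2.1.** *Let $k+r=mp$. The oper of Proposition 1.1 satisfies $\psi^m=0$. In particular, for $k=p-r$ the ring $\mathfrak z$ acts on $V_\lambda$ through $\mathcal O(\mathcal P_\lambda)$.*

*Proof.* Work over the image of $\mathfrak z$ in $\operatorname{End}(V_\lambda)$, and put
$$\mathsf D'=\sum_{j=0}^k(-1)^j\eta_j\,\partial_z^{k-j}.$$
Multiply (2.1) by $u^{k+r}$ and use Lemma 2.2. The result says that $\mathsf D\mathsf D'$ has full symbol $u^{k+r}$, so $\mathsf D\mathsf D'=\partial_z^{mp}$. The right side is central and $\mathsf D$ is monic, so $\mathsf D'\mathsf D=\partial_z^{mp}$ as well.

Hence $\psi^m=0$ on the formal disc at $o$. Since $\psi^m$ is a section of a vector bundle, it vanishes on all of $X\smallsetminus I$. $\square$

From now on $k=p-r$. If $\mathcal P_\lambda$ is empty, Theorem 2.1 gives $V_\lambda=0$, and the spectral theorem holds. In the proofs of §§4 and 5 we may therefore assume that $\mathcal P_\lambda$ is nonempty.

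## §3 Geometry of the Wronski map

Let $\mathrm{Fr}:X\to Y=X^{(1)}$ be the relative Frobenius morphism. We identify the points of $X$ and $Y$.

**Notation 3.1.** Let $\mathcal F$ be the stack of bundles $F$ on $Y$ of rank $r$ and degree $-d$, with a complete flag $F_{x,1}\subset\dots\subset F_{x,r}=F_x$ at each $x\in I$. It is smooth and irreducible. We write $\mathcal H(F,F')$ for the sheaf of flag-preserving maps.

Let $W$ be a bundle of rank $p$ on $Y$, with complete flags $W_x=W_x^0\supset\dots\supset W_x^p=0$ for $x\in I$. We write $\mathcal H(F,W)$ for the sheaf of maps which take each $F_{x,i}$ into $W_x^{e_i(x)}$.

Let $Q(W)$ be the scheme of pairs consisting of $F\in\mathcal F$ and a sheaf injection $\iota\in H^0(\mathcal H(F,W))$. It is closed in a flag bundle over a Quot scheme, so it is projective. Its expected dimension is
$$\epsilon(W)=\chi(\mathcal H(F,W))-\chi(\mathcal H(F,F))=r\deg W+pd-rk(g-1)-|\lambda| .$$

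**Lemma 3.1.** *The open subset of $Q(W)$ where $H^1(\mathcal H(F,W))=0$, if nonempty, is smooth and irreducible of dimension $\epsilon(W)$. Every component of $Q(W)$ has dimension at least $\epsilon(W)$.*

*Proof.* That subset is open in a vector bundle over an open substack of $\mathcal F$, which gives the first claim.

For the second, take an effective divisor $A'$ of large degree, disjoint from $I$. Then $Q(W(A'))$ is smooth along $Q(W)$, of dimension $\epsilon(W)+rp\deg A'$. Inside it, $Q(W)$ is the zero scheme of the section induced by $\iota$ of the vector bundle $\operatorname{Hom}(F,W(A')/W)$, which has rank $rp\deg A'$. $\square$

By $(*)$ there is a line bundle $N$ on $X$ with
$$r\deg N+r(r-1)(g-1)+pd=|\lambda| .$$
The fibre of $\mathrm{Fr}_*N$ at $x$ is $N/N(-px)$, and the order of vanishing gives it a complete flag. Put $Q=Q(\mathrm{Fr}_*N)$. Its expected dimension is zero.

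A point of $Q$, with values in any scheme, has a Wronskian
$$\mathrm{Wr}:\mathrm{Fr}^*\det F\longrightarrow N^r\otimes\omega_X^{r(r-1)/2}.$$
It is nonzero on every fibre, because $\Bbbk(Y)$ is the field of constants of $\Bbbk(X)$. We will often use the formula
$$\mathrm{Wr}(t^{a_1},\dots,t^{a_r})=\prod_{i<j}(a_j-a_i)\cdot t^{\sum a_i-r(r-1)/2}.\tag{3.1}$$
The coefficient is a unit when the $a_i$ are distinct elements of $[0,p-1]$.

Let $H$ be the kernel of $\mathrm{Fr}^*:\operatorname{Jac}Y\to\operatorname{Jac}X$. It is a finite group scheme of order $p^g$. By the projection formula it acts on $Q$, through $F\mapsto F\otimes\xi$. The next result is a parabolic form of the correspondence in [JP].

**Proposition 3.1.** *The scheme $Q$ is an $H$-torsor over $\mathcal P_\lambda$. Both schemes are finite.*

*Proof.* Put $Z_\lambda=\sum_x|\lambda(x)|\,x$. Let $C$ be the scheme of line bundles $\delta$ on $Y$ with
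$$\mathrm{Fr}^*\delta\cong N^r\otimes\omega_X^{r(r-1)/2}(-Z_\lambda).$$
It is an $H$-torsor. We construct an isomorphism $Q\to\mathcal P_\lambda\times C$. Fix an integer $b$ with $br\equiv1\pmod p$.

Let $F$ be a point of $Q$. Near $x\in I$, a basis adapted to the flag consists of functions $f_i$ divisible by $t^{e_i(x)}$. So $\mathrm{Wr}$ vanishes on $Z_\lambda$, and by comparing degrees its divisor is exactly $Z_\lambda$. By (3.1), the coefficient of $t^{e_i(x)}$ in $f_i$ is then a unit. Thus $F$ is a subbundle, and its flags are determined by the embedding. The operator
$$D_Ff=\mathrm{Wr}(f_1,\dots,f_r,f)/\mathrm{Wr}(f_1,\dots,f_r)$$
has kernel $F$ and zero $p$-curvature. At $x$ it has a regular singularity with exponents $e_i(x)$.

The conjugate $\mathrm{Wr}^{-b}D_F\,\mathrm{Wr}^{b}$ has no term of order $r-1$. It acts on a line bundle which differs from $N_0$ by a Frobenius pull-back. It is therefore a point of $\mathcal P_\lambda$, which we call *the oper of $F$*. Together with $\det F\in C$, this defines the morphism.

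To see that it is an isomorphism, it suffices to invert it on points with values in a local Artin ring $R$. Let $(D,\delta)$ be such a point. Let $\varpi$ be the section with divisor $Z_\lambda$ given by the defining isomorphism of $\delta$. Then $D_1=\varpi^bD\varpi^{-b}$ is an operator on $N$ with zero $p$-curvature and exponents $e_i(x)$. By Cartier descent [Ka, Theorem 5.1], its kernel $F$ is a rank $r$ subbundle of $\mathrm{Fr}_*N$ away from $I$, with invertible Wronskian.

At $x\in I$, regard $t^rD_1$ as an endomorphism of the free $R[[t^p]]$-module $R[[t]]$. Its minors of size $k+1$ vanish, since they vanish after inverting $t$. Modulo $t^p$ its matrix is triangular. The diagonal entries are zero at the $r$ positions $e_i(x)$, and are units at the other $k$ positions. So the endomorphism has constant rank $k$, and its kernel has a basis of the form $t^{e_i(x)}+(\text{higher terms})$.

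Hence the Wronskian of $F$ has divisor $Z_\lambda$, and $F\in Q(R)$. Abel's identity shows that $\mathrm{Wr}/\varpi$ is horizontal, so $\det F\cong\delta$ by Cartier descent. The two constructions are mutually inverse.

Under this isomorphism $H$ acts only on $C$, by $\delta\mapsto\delta\otimes\xi^r$. This action is simply transitive because $p\nmid r$. Finally, $Q$ is projective and $\mathcal P_\lambda\times C$ is affine, so both are finite. $\square$

The proposition and its proof are valid in any rank between $1$ and $p-1$.

**Lemma 3.2.** *Let $W$ be the Frobenius direct image of a line bundle. The subsheaves $F\subset W$ of a given rank $s<p$ and a given degree form a family of dimension at most $\chi(F,W/F)$.*

*Proof.* By Riemann–Roch, $\chi(F,W/F)$ is the degree of the Wronskian divisor. At each point, the sections of a subbundle have $s$ distinct orders of vanishing in $[0,p-1]$. By (3.1), the Wronskian divisor leaves finitely many possibilities for these orders. By Proposition 3.1, each possibility is realized by finitely many subbundles. This proves the bound for subbundles.

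The subsheaves of colength $l$ in their saturation then form a family of dimension at most $\chi(F,W/F)-pl+sl$. $\square$

Choose a reduced divisor $A$ on $X$ disjoint from $I\cup\{o\}$, and put
$$Q^+=Q(\mathrm{Fr}_*N(A)),\qquad n=r\deg A .$$
The scheme $Q^+$ contains $Q$ and has expected dimension $n$. Subtracting $Z_\lambda$ from the Wronskian divisor defines the *Wronski map*
$$\mathrm{wr}:Q^+\to\operatorname{Sym}^nX .$$

**Proposition 3.2.** *Suppose that $Q$ is nonempty and that $\deg A$ is large.*

1. *The scheme $Q^+$ is irreducible, and it is smooth of dimension $n$ along $Q$.*
2. *The scheme $Q$ is open and closed in the fibre $\mathrm{wr}^{-1}(rA)$.*
3. *Let $Z$ be a reduced divisor of degree $n$ disjoint from $I$, defined over an algebraically closed extension of $\Bbbk$. Let $\lambda'$ be obtained from $\lambda$ by adding the partition $(1,0,\dots,0)$ at each point of $Z$. Then $\mathrm{wr}^{-1}(Z)$ is the scheme of Proposition 3.1 for $\lambda'$ and $N(A)$.*

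*Proof.* (1) Put $W=\mathrm{Fr}_*N(A)$. We can write $N(A)$ as a Frobenius pull-back times a line bundle of degree in $[0,p-1]$. So the minimal slope of $W$ tends to infinity with $\deg A$. Smoothness along the finite scheme $Q$ follows from Lemma 3.1.

Fix $\kappa>1+|\lambda|+r^2|I|$. Consider those $F$ for which two consecutive Harder–Narasimhan slopes differ by more than $\kappa$. Let $F_1$ be the largest term of the filtration at which such a gap occurs, and put $F_2=F/F_1$. The slopes of $F_2$ are at most $-d/r+r\kappa$, so $\operatorname{Ext}^1(F_2,W)=0$ when $\deg A$ is large.

By Lemma 3.2, the subsheaf $F_1\subset W$ depends on at most $\chi(F_1,W/F_1)$ parameters. By the vanishing just noted, $F_2\subset W/F_1$ then depends on at most $\chi(F_2,W/F)$ parameters. The sum of these numbers is
$$\chi(F,W/F)+\chi(F_1,F_2)\le n+|\lambda|+1-\kappa .$$
The flags add at most $r^2|I|$ parameters, so the total is less than $n$.

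By Lemma 3.1, a general point of any component of $Q^+$ therefore has no such gap. Its slopes are at most $-d/r+r\kappa$, so $H^1(\mathcal H(F,W))=0$ when $\deg A$ is large. Irreducibility now follows from Lemma 3.1.

(2) Clearly $Q\subset\mathrm{wr}^{-1}(rA)$. Consider a deformation in $Q^+$ of a point of $Q$, over a local Artin ring. In a trivialization of $N(A)$ at $a\in A$, it has a basis
$$f_i=c_i+t^i+O(t^{r+1}),\qquad 1\le i\le r,$$
with the $c_i$ nilpotent. It lies in $Q$ exactly when all the $c_i$ vanish, at every $a$.

Let $\mathfrak c=(c_1,\dots,c_r)$. By (3.1), modulo $\mathfrak c^2$ the coefficient of $t^{r-i}$ in the Wronskian is a unit times $c_i$, plus a combination of the $c_j$ with $j>i$. If the deformation lies in $\mathrm{wr}^{-1}(rA)$, these coefficients vanish. Then $\mathfrak c=\mathfrak c^2$, so $\mathfrak c=0$.

(3) At a simple zero of the Wronskian the orders of vanishing are $0,\dots,r-2,r$. Over an Artin ring we may choose a basis consisting of functions $t^j+O(t^{r-1})$ for $0\le j\le r-2$, and one function $\alpha t^{r-1}+O(t^r)$. The value of the Wronskian at the point is a unit times $\alpha$, so $\alpha=0$. Hence there is a unique flag of the required type at each point of $Z$. $\square$

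The group $H$ acts freely on $Q^+$, as one sees from determinants. It preserves both the Wronski map and the oper of $F$. Put
$$\mathcal P^+=Q^+/H .$$
By Propositions 3.1 and 3.2, the projective scheme $\mathcal P^+$ is irreducible. Its fibre over $rA$ contains $\mathcal P_\lambda$ as an open and closed subscheme, and its geometric generic fibre is $\mathcal P_{\lambda'}$. By flat descent, $\mathcal P^+$ is regular of dimension $n$ along $\mathcal P_\lambda$.

## §4 A codimension estimate and the dimension of $V_\lambda$

Put $\Delta=\det\mathrm{Fr}_*N$. Let $\mathcal W$ be the smooth irreducible stack of flagged bundles $W$ of rank $p$ with an isomorphism $\det W\cong\Delta$. Let $\pi:\mathcal Z\to\mathcal W$ be the projective morphism with fibres $Q(W)$, and let $\mathcal U\subset\mathcal W$ be the open substack over which the fibres are finite. It contains $\mathrm{Fr}_*N$, whose fibre $Q$ is nonempty by assumption.

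**Lemma 4.1.** *The stack $\mathcal Z$ is smooth and irreducible, and $\pi$ is finite and flat over $\mathcal U$. The complement of $\mathcal U$ has codimension at least two, and $H^0(\mathcal U,\mathcal O)=\Bbbk$.*

*Proof.* Deformations of $(F,W,\iota)$ are controlled by the complex
$$\mathcal H(F,F)\oplus\mathcal H_0(W,W)\longrightarrow\mathcal H(F,W),\qquad(\alpha,\alpha')\mapsto\alpha'\iota-\iota\alpha,$$
placed in degrees $0$ and $1$. Here $\mathcal H_0$ denotes the traceless flag-preserving endomorphisms. The map is generically surjective because $r<p$. So $\mathbb H^2$ vanishes for this complex, and for every subcomplex of finite colength.

It follows that $\mathcal Z$ is smooth, of dimension $\dim\mathcal W$ because $\epsilon(W)=0$. It also follows that, for every $y\in Y$, restriction of $\iota$ to the fibre at $y$ is a smooth morphism to the corresponding stack of linear maps.

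For $y\notin I$, the non-injective linear maps have codimension $k+1\ge2$. For $y\in I$, a general compatible linear map is injective, and its image has exactly the prescribed Schubert position. So $\mathcal Z$ has a dense open substack on which $F$ is a subbundle in exact position at the points of $I$.

This open substack maps smoothly to the stack of extensions of bundles $0\to F\to W\to F''\to0$ with $\det W\cong\Delta$. Its fibres are products of orbits of parabolic groups in flag varieties, so they are connected. The stack of extensions is a vector bundle stack over the smooth connected stack of pairs $(F,F'')$ with $\det F\otimes\det F''\cong\Delta$. Hence $\mathcal Z$ is irreducible.

Over $\mathcal U$, the morphism $\pi$ is a finite morphism of smooth stacks of the same dimension, so it is flat. The preimage of $\mathcal W\smallsetminus\mathcal U$ is a proper closed substack of $\mathcal Z$, and all its fibres have positive dimension. This gives the codimension estimate. Functions on $\mathcal U$ therefore extend to $\mathcal W$, where they are constant by the argument following Theorem 1.2. $\square$

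For $F\in\mathcal F$ and $(F',W,\iota')\in\mathcal Z$, consider the complexes
$$\mathsf T=R\Gamma\bigl(Y,\ \mathcal H(F,W)/\iota'\mathcal H(F,F')\bigr),\qquad \mathsf T_0=R\Gamma\bigl(Y,\ \det F\otimes(\det F')^{-1}\otimes L\bigr).$$
Here $L$ is a fixed line bundle of degree $g-1$ without sections. Both complexes are perfect on $\mathcal F\times\mathcal Z$, with amplitude in $[0,1]$ and Euler characteristic zero. Their inverse determinants therefore have canonical sections $\theta$ and $\theta_0$.

**Lemma 4.2.** *We have $(\det\mathsf T\otimes\det\mathsf T_0)^{-1}\cong\mathcal L\boxtimes\mathcal L'$, where $\mathcal L'$ is a line bundle on $\mathcal Z$ and*
$$\mathcal L=\det R\Gamma(F^*)^{-k}\otimes\det R\Gamma(\det F\otimes\Delta^{-1}\otimes L)^{-1}\otimes\bigotimes_{x,i}(F_{x,i}/F_{x,i-1})^{-\lambda_i(x)} .$$
*Scalar automorphisms of $F$ act trivially on $\mathcal L$.*

*Proof.* For families of bundles $F_1,F_2$ of ranks $r_1,r_2$ there is, up to a constant line, a functorial isomorphism [De]
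$$\det R\Gamma(F_1\otimes F_2)\cong\det R\Gamma(F_1)^{r_2}\otimes\det R\Gamma(F_2)^{r_1}\otimes\langle\det F_1,\det F_2\rangle,$$
where the last factor is the Deligne pairing. Apply it to $F^*\otimes W$, to $F^*\otimes F'$ and to $\mathsf T_0$. The only factor which involves both $F$ and $F'$ is $\langle\det F,\det F'\rangle$. It occurs with opposite exponents in $\det\mathsf T$ and $\det\mathsf T_0$, and so cancels. The remaining factors involving $F$ give the first two terms of $\mathcal L$.

The flag conditions contribute $F_{x,i}/F_{x,i-1}$ with exponent $-e_i(x)+(r-i)=-\lambda_i(x)$. The last assertion holds because both Euler characteristics are zero. $\square$

**Lemma 4.3.** *For $W\in\mathcal U(\Bbbk)$, the restriction of $\theta\theta_0$ to $Q(W)\times Q(W)$ is a nondegenerate tensor in $H^0(Q(W),\mathcal L)\otimes H^0(Q(W),\mathcal L')$.*

*Proof.* Embed $Q(W)$ in $\tilde Q=Q(W(A'))$ as in Lemma 3.1. Along $Q(W)$ the scheme $\tilde Q$ is smooth of dimension $q=rp\deg A'$. The finite scheme $Q(W)$ is the zero scheme of a section $\sigma$ of the rank $q$ bundle $C^1=\operatorname{Hom}(F,W(A')/W)$. In particular, its ring of functions $O$ is Gorenstein.

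Near $Q(W)\times Q(W)$ in $\tilde Q\times Q(W)$, the spaces
$$C^0=H^0\bigl(\mathcal H(F,W(A'))/\iota'\mathcal H(F,F')\bigr)$$
also form a vector bundle of rank $q$. The restriction map $\alpha:C^0\to C^1$ represents $\mathsf T$, so $\theta=\det\alpha$.

The embedding $\iota$ defines a section $\phi$ of $C^0$ with $\alpha\phi=\sigma$. This section vanishes exactly where $\iota$ factors through a flag-preserving map $F\to F'$. Such a map is an isomorphism, since the degrees agree. So the zero scheme of $\phi$ is the diagonal.

Thus both $\sigma$ and $\phi$ are regular sequences wherever they vanish. For two regular sequences related by $\sigma=\alpha\phi$, one has
$$(\sigma):(\phi)=(\sigma,\det\alpha)$$
by [BH, Corollary 2.3.10]. Off the diagonal the same formula follows from Cramer's rule. Hence, after trivializing the line bundles, $\theta$ generates the annihilator of the diagonal ideal in $O\otimes O$.

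This annihilator is $\operatorname{Hom}_O(O^*,O)$. Since $O$ is Gorenstein, a generator of it is an isomorphism. Finally $\theta_0$ is a unit along the diagonal, so $\theta\theta_0$ is also a generator. $\square$

**Proposition 4.1.** *For every $W\in\mathcal U(\Bbbk)$, evaluation $H^0(\mathcal F,\mathcal L)\to H^0(Q(W),\mathcal L)$ is bijective.*

*Proof.* The tensor of Lemma 4.3 is the image of an element of $H^0(\mathcal F,\mathcal L)\otimes H^0(Q(W),\mathcal L')$. As it is nondegenerate, evaluation is surjective.

The same argument in the other factor shows that the vector bundle $\pi_*\mathcal L'$ on $\mathcal U$ is generated by global sections. By Lemma 4.3, this bundle is dual to $\pi_*\mathcal L$.

Suppose that $s\in H^0(\mathcal F,\mathcal L)$ vanishes on one fibre $Q(W)$. Its pairing with any global section of $\pi_*\mathcal L'$ is a function on $\mathcal U$ which vanishes at $W$. By Lemma 4.1 this function is zero. So $s$ vanishes on $\pi^{-1}(\mathcal U)$, and hence on $\mathcal Z$.

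The map $\mathcal Z\to\mathcal F$ is surjective, since one may take $W=F\oplus F''$ with suitable flags. Therefore $s=0$. $\square$

**Theorem 4.1.** $\dim V_\lambda=r^g\operatorname{length}\mathcal P_\lambda$.

*Proof.* Let $\mathcal G$ be the direct image of $\mathcal L$ under $\det:\mathcal F\to\operatorname{Pic}^{-d}Y$. By Propositions 3.1 and 4.1,
$$h^0(\mathcal G)=\operatorname{length}Q=p^g\operatorname{length}\mathcal P_\lambda .$$

Transport $\Lambda$ to $Y$. This does not change $\dim V_\lambda$, since $Y$ is obtained from $X$ by an automorphism of $\Bbbk$. Pull $\mathcal G$ back along the étale covering
$$\operatorname{Jac}Y\to\operatorname{Pic}^{-d}Y,\qquad\xi\mapsto\Lambda^{-1}\otimes\xi^r,$$
of degree $r^{2g}$. On this covering we may write $F=E^*\otimes\xi$ with $\det E\cong\Lambda$. The choice of this last isomorphism does not affect sections, because scalars act trivially on $\mathcal L$.

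Direct image along the flag varieties turns the last factor of $\mathcal L$ into $\mathbb S_\lambda$. Hence the pull-back of $\mathcal G$ is $V_\lambda\otimes\mathcal N$, where $\mathcal N$ is a line bundle whose class is $rk+r^2=rp$ times the principal polarization.

The line bundle $\mathcal N$ has no higher cohomology. The covering has degree prime to $p$, so $\mathcal G$ has none either. Thus
$$h^0(\mathcal G)=\chi(\mathcal G)=r^{-2g}(rp)^g\dim V_\lambda .$$
Comparing the two expressions proves the theorem. $\square$

**Remark 4.1.** The proof of Proposition 4.1, and the computation of $h^0(\mathcal G)$ in terms of $V_\lambda$, remain valid in characteristic zero, with $p$ read as the integer $r+k$. They need only one nonempty finite fibre $Q(W)$. Lift $\mathrm{Fr}_*N$ and its flags to $\mathbb W$. By the equations in Lemma 3.1, the scheme $Q$ then lifts to a finite flat $\mathbb W$-scheme. So $\dim V_\lambda$ is the usual Verlinde number, and Theorem 4.1 gives the formula of [Jo] and [W1] for all $p>r$. We will not use this.

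## §5 Colliding points and the spectral theorem

Choose $A$ as in Proposition 3.2. Let $S\subset\operatorname{Sym}^nX$ be the open set of divisors which avoid $I\cup\{o\}$ and have all multiplicities at most $r$. Expanding the oper of $F$ at $o$ gives a homomorphism from $\mathfrak z$ to the functions on $\mathcal P^+|_S$.

Let $\rho:X^n\to\operatorname{Sym}^nX$ be the quotient map. On $\mathcal M\times S$ put
$$\mathcal V=(\rho_*E^{\boxtimes n})^{S_n}.$$
Over $S$ the stabilizers in $S_n$ have order prime to $p$. So $\mathcal V$ is a vector bundle, and its formation commutes with base change. At a reduced divisor $Z$ it is $\bigotimes_{z\in Z}E_z$.

For an affine $S$-scheme $T$, set
$$\mathsf H(T)=H^0(\mathcal M\times T,\ \Theta^k\otimes\mathbb S_\lambda\otimes\mathcal V).$$
By §1 this is a $\mathfrak z\otimes\mathcal O(T)$-module, functorially in $T$. Let $\mathsf H_0$ be its value at the point $rA$. Let $\mathsf H_0'\subset\mathsf H_0$ be the sum of the generalized eigenspaces of $\mathfrak z$ belonging to points of $\mathcal P_\lambda$.

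**Lemma 5.1.** *There is an injection of $\mathfrak z$-modules $\mathsf H_0'\to V_\lambda$.*

*Proof.* The fibre of $\mathcal V$ at $rA$ is a tensor product over the points $a\in A$. The ring of the fibre of $X^r\to\operatorname{Sym}^rX$ over $ra$ is the coinvariant algebra of $S_r$. Since $p>r$, this is the regular representation.

Filter that ring by the powers of its maximal ideal. By Schur–Weyl duality, the factor at $a$ acquires a functorial filtration with quotients $\mathbb S_\nu(E_a)$, where $|\nu|=r$. The partition $(1^r)$ occurs exactly once.

Hence $\mathsf H_0$ has a $\mathfrak z$-stable filtration whose quotients embed in spaces $V_{\lambda,\nu}$, obtained by adding a partition $\nu(a)$ of $r$ at each $a\in A$. The collection in which every $\nu(a)$ is $(1^r)$ occurs once, and it gives $V_\lambda$.

Suppose that a point of $\mathcal P_\lambda$ is an eigenvalue on $V_{\lambda,\nu}$. This oper is regular at $a$, so its exponents there are $0,\dots,r-1$. By Proposition 1.1, the nonnegative integers $\nu_i(a)+r-i$ are then congruent modulo $p$ to $1,\dots,r$ in some order. Their sum is $1+\dots+r$, so they are equal to $1,\dots,r$. Thus $\nu(a)=(1^r)$ for all $a$, and only one quotient of the filtration contributes to $\mathsf H_0'$. $\square$

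**Theorem 5.1.** *Let $X$ be smooth and $k=p-r$. Then $V_\lambda$ is a free $\mathcal O(\mathcal P_\lambda)$-module of rank $r^g$.*

*Proof.* Let $(R,\mathfrak m)$ be the completed local ring of $S$ at $rA$, and let $\Omega$ be its field of fractions. Let $B$ be the product of the completed local rings of $\mathcal P^+$ at the points of $\mathcal P_\lambda$. By §3, the ring $B$ is regular of dimension $n$ and finite over $R$, and
$$B/\mathfrak mB=\mathcal O(\mathcal P_\lambda).$$
So $B$ is free over $R$, of rank $\operatorname{length}\mathcal P_\lambda$. Moreover $\operatorname{Spec}B$ is open and closed in $\mathcal P^+_R$. By Nakayama's lemma, $\mathfrak z\otimes R\to B$ is surjective.

We first examine the generic point $\zeta$ of $S$. The scheme $\mathcal P^+$ is irreducible and generically reduced, so $\mathcal O(\mathcal P^+_\zeta)$ is a field. Apply Theorems 2.1 and 4.1 to $\lambda'$, over an algebraic closure of $\Bbbk(\zeta)$. They show that $\mathsf H(\zeta)$ is a vector space of dimension $r^g$ over this field.

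Hence $\mathsf H(\Omega)$ is free of rank $r^g$ over $\mathcal O(\mathcal P^+_\Omega)$. Let $\mathcal T_\Omega$ be its summand belonging to the factor $B\otimes_R\Omega$. By Theorem 4.1,
$$\dim_\Omega\mathcal T_\Omega=r^g\operatorname{length}\mathcal P_\lambda=\dim V_\lambda .\tag{5.1}$$

Next we extend $\mathcal T_\Omega$ over $R$. Choose a quasi-compact open substack of $\mathcal M$ whose complement has codimension at least two, and an affine smooth cover of it. By descent there is a map $K^0\to K^1$ of projective, hence free, $R$-modules such that
$$\mathsf H(T)=\ker\bigl(K^0\otimes_R\mathcal O(T)\to K^1\otimes_R\mathcal O(T)\bigr)$$
for all noetherian affine $R$-schemes $T$. Choose a direct summand $K\subset K^0$ of finite rank with $\mathcal T_\Omega\subset K\otimes\Omega$.

Let $\Gamma$ be the closure of the point $\mathcal T_\Omega$ in the Grassmannian of $K$, and let $\mathcal T$ be the tautological subbundle on $\Gamma$. The scheme $\Gamma$ is integral, and it is proper and birational over $\operatorname{Spec}R$. For an affine open $T\subset\Gamma$ we have
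$$\mathcal T(T)=\mathcal T_\Omega\cap\bigl(K^0\otimes\mathcal O(T)\bigr)=\mathcal T_\Omega\cap\mathsf H(T).$$
So $\mathcal T(T)$ is stable under $\mathfrak z$, and $\mathfrak z\otimes R$ acts on it through $B$.

Let $y$ be a closed point of the special fibre of $\Gamma$. Then $\mathcal T_y$ is a subspace of $\mathsf H_0$ on which $\mathfrak z$ acts through $\mathcal O(\mathcal P_\lambda)$. It is therefore contained in $\mathsf H'_0$. By (5.1) and Lemma 5.1,
$$\mathcal T_y=\mathsf H_0'\cong V_\lambda .$$
In particular $\mathcal T_y$ does not depend on $y$, so the special fibre of $\Gamma$ has only one point. Thus $\Gamma$ is finite and birational over the normal scheme $\operatorname{Spec}R$, and $\Gamma=\operatorname{Spec}R$.

We have obtained a $B$-module $\mathcal T$ which is finite and free over $R$, with $\mathcal T/\mathfrak m\mathcal T\cong V_\lambda$. It has depth $n$ at every maximal ideal of the regular ring $B$. By the Auslander–Buchsbaum formula it is projective over $B$. Its rank is $r^g$ at every generic point, so it is free of rank $r^g$. Reducing modulo $\mathfrak m$ proves the theorem. $\square$

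**Corollary 5.1.** *Let $\sigma\in\mathrm{Op}_\lambda(\Bbbk)$. The joint eigenspace of the Hamiltonians on $V_\lambda$ with eigenvalue $\sigma$ has dimension $r^g$ if $\sigma$ is dormant, and is zero otherwise. The Hamiltonians are simultaneously diagonalizable if and only if $\mathcal P_\lambda$ is reduced.*

*Proof.* The ring $\mathcal O(\mathcal P_\lambda)=B/\mathfrak mB$ is a complete intersection, so each of its local factors has a one-dimensional socle. Now apply Theorem 5.1. $\square$

For $r=2$, $I=\emptyset$ and a general curve of genus $g\ge2$, the scheme of dormant opers is reduced [Mc]. The theta functions of level $p-2$ are then the direct sum of eigenspaces of dimension $2^g$, one for each dormant oper.

## §6 Nodal curves and factorization

Let $X$ be irreducible of arithmetic genus $g$ with $l$ nodes, and let $\widetilde X$ be its normalization. The definitions of $\mathcal M$, of $V_\lambda$ and of the Hamiltonians at $o$ need no change.

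We define $\mathcal P_\lambda$ as the scheme of dormant opers on $\widetilde X$ with the prescribed exponents at $I$, and with regular singularities at the two points $x_1,x_2$ over each node. The indicial polynomials at these points are required to satisfy
$$\chi_{x_2}(a)=(-1)^r\chi_{x_1}(r-1-a).\tag{6.1}$$

Let $\mu$ run through the assignments, to each node, of a partition with $k\ge\mu_1\ge\dots\ge\mu_r=0$. Put $\mu^*_i=\mu_1-\mu_{r+1-i}$. Let $\widetilde V_\mu$ and $\widetilde{\mathcal P}_\mu$ be the space of theta functions and the scheme of dormant opers on $\widetilde X$ for the data $\lambda$ at $I$, $\mu$ at the points $x_1$, and $\mu^*$ at the points $x_2$. These data satisfy $(*)$ and (6.1).

**Theorem 6.1.** *Let $k=p-r$.*

1. *There is a canonical decomposition of $\mathfrak z$-modules $V_\lambda=\bigoplus_\mu\widetilde V_\mu$.*
2. *The scheme $\mathcal P_\lambda$ is the disjoint union of the distinct schemes among the $\widetilde{\mathcal P}_\mu$. Each nonempty one arises from exactly $r^l$ assignments $\mu$.*
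3. *The space $V_\lambda$ is a free $\mathcal O(\mathcal P_\lambda)$-module of rank $r^g$.*

*Proof.* (1) A bundle on $X$ is a bundle $E$ on $\widetilde X$ together with an isomorphism $E_{x_1}\cong E_{x_2}$ at each node, compatible with determinants. The line bundle $\Theta$ is pulled back from the stack of bundles on $\widetilde X$. So $V_\lambda$ is a space of theta functions on $\widetilde X$, with coefficients in the $G\times G$-module $\Bbbk[G]$ at each pair $x_1,x_2$.

This module has a filtration with quotients $\mathbb S_\mu\otimes\mathbb S_{\mu^*}$, one for each dominant weight, in any order compatible with dominance [Ja, II.4.20]. The weights with $\mu_1\le k$ may be taken first. Their modules are simple [Ja, II.5.6], so their matrix coefficients form a direct sum in $\Bbbk[G]$. This sum is the corresponding step of the filtration.

The other quotients contribute no sections. Indeed, their sections are those of a line bundle on the stack of bundles with complete flags. That line bundle has degree $k-\mu_1<0$ on the Hecke lines at $x_1$ belonging to the affine simple root, and these lines cover the stack. This proves (1), because the construction does not involve the point $o$.

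(2) Let $D$ be a dormant oper over a ring $R$, with a regular singularity at $t=0$. Then $t^rD$ divides
$$t^p\partial^p=(t\partial)^p-t\partial$$
on the right. As $t^rD$ is monic in $t\partial$, the division takes place in $R[[t]][t\partial]$. Setting $t=0$ shows that the indicial polynomial divides $a^p-a$. It is therefore locally constant on $\operatorname{Spec}R$, and its roots are $r$ distinct elements of $\mathbb F_p$ with sum $r(r-1)/2$.

Choose one root and subtract it from all of them. Write the results as $\mu_i+r-i\in[0,p-1]$, in decreasing order. This defines a partition $\mu$ with $\mu_1\le k$ and $\mu_r=0$. The condition on the sum shows that the chosen root is $-|\mu|/r$. So the indicial polynomial equals $\chi_\mu$ for exactly $r$ partitions $\mu$. Doing this at every node proves (2).

(3) By Theorem 5.1, each $\widetilde V_\mu$ is free of rank $r^{g-l}$ over $\mathcal O(\widetilde{\mathcal P}_\mu)$. Now combine (1) and (2). $\square$

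Thus on a nodal curve the summands of the factorization, taken in groups of $r^l$, are the joint eigenspaces of those Hamiltonians which record the indicial polynomials at the nodes.

## References

[BD] A. Beilinson and V. Drinfeld, *Quantization of Hitchin's integrable system and Hecke eigensheaves*, preprint.

[Be] P. Belkale, *The strange duality conjecture for generic curves*, J. Amer. Math. Soc. **21** (2008), 235–258.

[BH] W. Bruns and J. Herzog, *Cohen–Macaulay rings*, Cambridge University Press, 1993.

[BT] R. Bezrukavnikov and R. Travkin, *Quantization of Hitchin integrable system via positive characteristic*, with an appendix by R. Bezrukavnikov, T.-H. Chen and X. Zhu, arXiv:1603.01327.

[CM] A. Chervov and A. Molev, *On higher order Sugawara operators*, Int. Math. Res. Not. (2009), arXiv:0808.1947.

[De] P. Deligne, *Le déterminant de la cohomologie*, Contemp. Math. **67** (1987), 93–177.

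[EFK] P. Etingof, E. Frenkel and D. Kazhdan, *An analytic version of the Langlands correspondence for complex curves*, arXiv:1908.09677.

[Fa] G. Faltings, *Algebraic loop groups and moduli spaces of bundles*, J. Eur. Math. Soc. **5** (2003), 41–68.

[FB] E. Frenkel and D. Ben-Zvi, *Vertex algebras and algebraic curves*, second edition, Amer. Math. Soc., 2004.

[FF] B. Feigin and E. Frenkel, *Affine Kac–Moody algebras at the critical level and Gelfand–Dikii algebras*, Int. J. Mod. Phys. A **7**, Suppl. 1A (1992), 197–215.

[GLZ] S. Garoufalidis, T. T. Q. Lê and D. Zeilberger, *The quantum MacMahon master theorem*, Proc. Natl. Acad. Sci. USA **103** (2006), 13928–13931.

[Ja] J. C. Jantzen, *Representations of algebraic groups*, second edition, Amer. Math. Soc., 2003.

[Jo] K. Joshi, *The degree of the dormant operatic locus*, Int. Math. Res. Not. (2017).

[JP] K. Joshi and C. Pauly, *Hitchin–Mochizuki morphism, opers and Frobenius-destabilized vector bundles over curves*, Adv. Math. **274** (2015), 39–75.

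[Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS **39** (1970), 175–232.

[Ma] O. Mathieu, *Formules de caractères pour les algèbres de Kac–Moody générales*, Astérisque **159–160** (1988).

[Mc] S. Mochizuki, *Foundations of $p$-adic Teichmüller theory*, Amer. Math. Soc. and International Press, 1999.

[MO] A. Marian and D. Oprea, *The level-rank duality for non-abelian theta functions*, Invent. Math. **168** (2007), 225–247.

[Mo] A. Molev, *Sugawara operators for classical Lie algebras*, Amer. Math. Soc., 2018.

[MTV] E. Mukhin, V. Tarasov and A. Varchenko, *Schubert calculus and representations of the general linear group*, J. Amer. Math. Soc. **22** (2009), 909–940.

[NR] M. S. Narasimhan and T. R. Ramadas, *Factorisation of generalised theta functions I*, Invent. Math. **114** (1993), 565–623.

[Ry] L. Rybnikov, *A proof of the Gaudin Bethe Ansatz conjecture*, arXiv:1608.04625.

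[Su] X. Sun, *Degeneration of moduli spaces and generalized theta functions*, J. Algebraic Geom. **9** (2000), 459–527.

[SZ] X. Sun and M. Zhou, *A finite dimensional proof of Verlinde formula*, arXiv:2001.11647.

[Ta] D. Talalaev, *The quantum Gaudin system*, Funct. Anal. Appl. **40** (2006), 73–77.

[Va] A. Varchenko, *Remarks on the Gaudin model modulo $p$*, arXiv:1708.06264.

[W1] Y. Wakabayashi, *A theory of dormant opers on pointed stable curves*, Astérisque **432** (2022).

[W2] Y. Wakabayashi, *Gaudin model modulo $p$, Tango structures, and dormant Miura opers*, arXiv:1905.03364.
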